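\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\ext}{{\R^n\backslash\K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Wave equations exterior to almost every obstacle]{Almost global existence for quasilinear wave equations exterior to almost every obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small solutions of quasilinear wave equations outside a compact obstacle that is subject to no geometric condition. The known long time existence theorems require polynomial decay of local energy, which fails for smooth obstacles with a stable trapped ray. We show that, for each finite $k\ge4$, this decay holds for almost every obstacle of class $C^k$, whatever its trapped rays. For $k$ large it follows that, outside almost every obstacle, the lifespan is at least $\exp(c/\eps)$ in four dimensions and is infinite in higher dimensions. The main step is a polynomial lower bound for the normal derivatives of the eigenfunctions of almost every bounded domain. It combines variations of the boundary, a flux identity for a focused beam, and an estimate of Logunov and Malinnikova.
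\end{abstract}

\maketitle

\section{Introduction}

In this article, we remove the geometric hypothesis from the small data theory of quasilinear wave equations in exterior domains, for almost every obstacle. Helms and Metcalfe \cite{HM} proved that, in four dimensions, solutions of size $\eps$ exist up to time $\exp(c/\eps)$ if the local energy of linear waves decays fast enough, with a loss of derivatives. We prove that an arbitrarily small random $C^k$ perturbation of any obstacle has this decay with probability one. This is so even when the perturbed obstacle has stable trapped rays.

Let us describe the problem. An \emph{obstacle} is a compact set $\K\subset\{x\in\R^n:|x|<1\}$ with $C^k$ boundary and connected complement. It may have several components. We consider
\begin{equation}\label{main}
\begin{cases}
\Box u=Q(u,u',u''),\quad (t,x)\in\R_+\times\ext,\\
u(t,\cdot)|_{\partial\K}=0,\\
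u(0,\cdot)=f,\quad\partial_tu(0,\cdot)=g,
\end{cases}
\end{equation}
where $\Box=\partial_t^2-\Delta$ and $u'$ is the space-time gradient. As in the proofs of \cite{HM}, we keep only the quadratic terms:
\[
Q(u,u',u'')=A(u,u')+B^{\alpha\beta}(u,u')\partial_\alpha\partial_\beta u,
\]
with $A$ a quadratic form and $B^{\alpha\beta}=B^{\beta\alpha}$ linear.

The shape of $\K$ enters through the following estimate for Dirichlet solutions of $\Box u=0$ whose data are supported in $\{|x|<R\}$:
\begin{equation}\label{led}
\|u'(t,\cdot)\|_{L^2(|x|<R)}\lesssim\la t\ra^{-\sigma}\sum_{j\le D}\|\partial_t^ju'(0,\cdot)\|_2 .
\end{equation}
The hypothesis of \cite{HM} is an estimate of this kind with $\sigma>2$. Such estimates are known for nontrapping obstacles and for certain unions of strictly convex bodies, whose trapped rays are hyperbolic; see \cite{Ikawa,Vac}. For a general smooth obstacle, Burq \cite{Burq} showed that the local energy decays logarithmically and that the cutoff resolvent grows at most exponentially. These rates cannot be improved in general. In particular, a nonresonant elliptic periodic ray outside a smooth obstacle carries quasimodes with error $O(\lambda^{-\infty})$, and then \eqref{led} fails for all $\sigma>0$ and $D$; see \cite{Ralston,CP}.

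We next define ``almost every''. Let $\Sigma$ be a smooth compact hypersurface with unit normal $\nu_0$. Let $d>0$ be such that $(q,s)\mapsto q+s\nu_0(q)$ embeds $\Sigma\times(-3d,3d)$. For $p\in C^k(\Sigma)$ with $|p|<2d$, put $\Sigma_p=\{q+p(q)\nu_0(q)\}$. Every compact $C^k$ hypersurface has the form $\Sigma_{p_0}$ with $|p_0|<d$ for some $\Sigma$ and $d$.

Fix $V_0\in C_c^\infty(\{|x|<2\})$ with $0\le V_0\le1$ and $V_0=1$ on the unit ball. For $\ell\ge1$, let $I_\ell$ be a maximal $2^{-\ell}$-separated subset of $\Sigma$, and let $V_{\ell,z}(q)=V_0(2^\ell(q-z))$ for $z\in I_\ell$. Set
\begin{equation}\label{random}
p_\omega=p_0+\sum_{\ell\ge1}a_\ell\sum_{z\in I_\ell}\omega_{\ell,z}V_{\ell,z},\qquad a_\ell=c_0\,2^{-(k+1)\ell},
\end{equation}
where the $\omega_{\ell,z}$ are independent and uniform on $[-1,1]$. The series converges in $C^k$, and $\|p_\omega-p_0\|_{C^k}\lesssim c_0$. A property holds for \emph{almost every} $C^k$ obstacle, or bounded domain, if for every $\Sigma$, every $p_0$ and every small $c_0>0$ it holds almost surely for the one bounded by $\Sigma_{p_\omega}$. This is a form of prevalence \cite{HSY}, and it implies density in $C^k$.

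Our existence theorem is the following.

\begin{theorem}\label{thm1}
Let $n\ge4$ and $k\ge\lfloor n/2\rfloor+4$. For almost every $C^k$ obstacle $\K$ there is an integer $N$ with the following property. Given $Q$ and $R_0$, there are $c,\eps_0>0$ such that, if $f,g\in C_c^\infty(\ext)$ are supported in $\{|x|<R_0\}$ and
\[
\|f\|_{H^N}+\|g\|_{H^{N-1}}\le\eps\le\eps_0,
\]
then \eqref{main} has a unique solution with $\partial_t^ju\in C([0,T_\eps);H^{\lfloor n/2\rfloor+4})$ for all $j$, where
\[
T_\eps=\exp(c/\eps)\quad\text{if }n=4,\qquad T_\eps=\infty\quad\text{if }n\ge5 .
\]
\end{theorem}

It rests on a linear theorem, which is our principal result. Let $R(\lambda)$ be the outgoing Dirichlet resolvent $(-\Delta-\lambda^2)^{-1}$ on $\ext$.

\begin{theorem}\label{thm2}
Let $n\ge3$ and $k\ge4$. For almost every $C^k$ obstacle and each $\chi\in C_c^\infty(\R^n)$ there is $D$ such that
\begin{equation}\label{res}
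\|\chi R(\lambda)\chi\|_{L^2\to L^2}\lesssim\la\lambda\ra^D,\qquad\lambda\in\R .
\end{equation}
Moreover, \eqref{led} holds for every $R$ and every $\sigma<n-1$, with $D$ depending on these. If $n$ is odd, it holds for every $\sigma$.
\end{theorem}

Thus logarithmic decay is exceptional among obstacles of any fixed finite smoothness. The quasimodes mentioned above show that $k=\infty$ cannot be allowed. The loss $D$, and hence $N$, depends on the obstacle and is not made explicit.

For $n=4$ and no obstacle, the bound $\exp(c/\eps)$ is due to H\"ormander \cite{Hor}. It was proved for star-shaped obstacles in \cite{DMSZ} and under \eqref{led} in \cite{HM}. Zha and Zhou \cite{ZZ} obtained the sharp bound $\exp(c/\eps^2)$ for star-shaped obstacles; we do not pursue that exponent here. For $n\ge5$, global existence outside star-shaped obstacles is in \cite{MS5}. We know of no earlier long time result for \eqref{main} that permits a stable trapped ray. The closest linear result is that of Lafontaine, Spence and Wunsch \cite{LSW}, who bound the resolvent polynomially for every obstacle once a set of frequencies of small measure is removed. Decay in time requires all frequencies, and Theorem \ref{thm2} removes a null set of obstacles instead.

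We deduce Theorem \ref{thm2} from a statement about bounded domains. Let $E_j=\lambda_j^2$ be the Dirichlet eigenvalues of $\D$, and let $e_j$ be real orthonormal eigenfunctions.

\begin{theorem}\label{thm3}
Let $n\ge2$ and $k\ge4$. For almost every bounded connected $C^k$ domain $\D\subset\R^n$ and every nonempty open $\Gamma\subset\partial\D$ there is $D$ such that, for all large $j$,
\[
E_{j+1}-E_j\ge j^{-D},\qquad\|\partial_\nu e_j\|_{L^2(\Gamma)}\ge j^{-D}.
\]
\end{theorem}

The mechanism is that a slightly rough wall scatters a trapped wave in all directions. This is familiar in optics \cite{GPI}, and it is related to the removal of embedded eigenvalues by Fermi's golden rule \cite{PS,AHS}. Variations of the boundary or the metric have long been used for qualitative generic properties, such as simplicity of the spectrum \cite{Mich,Uhl} and unique continuation \cite{LZ}.

Here is the quantitative argument. If $\partial_\nu e_j$ is very small on $\Gamma$, then almost surely so are its derivatives in the variables $\omega_{\ell,z}$. These derivatives are essentially the products $\N(y,x)\partial_\nu e_j(x)$ with $y\in\Gamma$, where $\N$ is the Dirichlet-to-Neumann kernel. The key point is that $\N$ cannot be small between two parts of the boundary that see each other, however strong the trapping. Indeed, $\N$ is real and symmetric, whereas a beam passing from one part to the other carries a nonzero flux. The smallness of $\partial_\nu e_j$ therefore spreads along chords to the whole boundary, contradicting Rellich's identity. A related use of propagation to bound resolvents from below appears in \cite{DDZ}.

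Since $D$ may exceed $k$, the theorem of \cite{HM} cannot simply be quoted to obtain Theorem \ref{thm1}. We give a proof in which only time derivatives are lost. It uses the Sobolev inequality of Du and Zhou \cite{DZ} and an $L^1$ estimate in time modelled on the boundary term estimates of Metcalfe and Sogge \cite{MS3,MS2}. It needs no scaling vector field.

Section 2 contains the two probabilistic estimates. Section 3 contains the pointwise estimates for eigenfunctions and the proof of Theorem \ref{thm3}. In Section 4 we prove Theorem \ref{thm2} and the linear estimates needed for Theorem \ref{thm1}, which is proved in Section 5.

\section{Variations of the boundary}

In this section and the next, $\Sigma$ bounds a bounded connected domain, $\nu_0$ is its outer normal, and $\D=\D_p$ is the domain bounded by $\Sigma_p$. We identify $\partial\D$ with $\Sigma$. We write $\nu$ for the outer normal of $\D$, and put
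\[
\kappa=\nu\cdot\nu_0\approx1,\qquad\psi_j=\partial_\nu e_j .
\]
The index $j$ is always large. The functions \eqref{random} with $|\omega_{\ell,z}|\le2$ are bounded in $C^4$, so the constants in this section are uniform in $\omega$. Domain monotonicity, the Schauder estimates and Rellich's identity $2E_j=\int_{\partial\D}(x\cdot\nu)\psi_j^2$ give
\begin{equation}\label{basic}
\lambda_j\approx j^{1/n},\qquad\|e_j\|_{C^3(\overline\D)}\le j^C,\qquad\|\psi_j\|_{L^2(\partial\D)}\gtrsim1 .
\end{equation}

Fix $A$, and let $V=V_{\ell,z}$ with $2^\ell\le j^A$. Exponents $C$ may depend on $A$. Take $\beta_0\in C_c^\infty(-3d,3d)$ equal to one on $[-2d,2d]$, and define the smooth vector field
\[
Y(q+s\nu_0(q))=\beta_0(s)V(q)\nu_0(q).
\]
Its flow carries $\D_p$ to $\D_{p+\tau V}$. Let $\A=Y\cdot\nabla+\frac12\operatorname{div}Y$. Conjugation by the unitary group $e^{\tau\A}$ turns $-\Delta$ on $\D_{p+\tau V}$ into a self-adjoint operator $P_\tau$ on $\D_p$ with domain $H^2\cap H_0^1$. Its coefficients are smooth, and
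\begin{equation}\label{Ptau}
\|\partial_\tau P_\tau\|_{H^2\to L^2}+\|\partial_\tau^2P_\tau\|_{H^2\to L^2}\le j^C,\qquad|\tau|\le j^{-C}.
\end{equation}
Its derivative at $\tau=0$ is $\dot P=[\Delta,\A]$. For real $v\in H^3\cap H_0^1$ we have $\la\A v,v\ra=0$, and Green's formula gives Hadamard's formula in the form
\begin{equation}\label{had}
\la\dot Pv,v\ra=-\int_{\partial\D}\kappa V|\partial_\nu v|^2+2\la\A v,(\Delta+E)v\ra,\qquad E\in\R .
\end{equation}

\subsection{Gaps between eigenvalues}

\begin{lemma}\label{gap}
There is $D_0$ such that, almost surely, $E_{j+1}-E_j\ge j^{-D_0}$ for all large $j$.
\end{lemma}

\begin{proof}
Suppose that $E_{j+1}-E_j\le\delta$. By \eqref{basic} there is $x_0\in\partial\D$ with $|\psi_j(x_0)|\ge c$. Choose a unit vector $v$ in the real span of $e_j,e_{j+1}$ with $\partial_\nu v(x_0)=0$. We may fix $\ell$, depending only on $j$ and with $2^\ell\le j^C$, so that $\psi_j$ and $\partial_\nu v$ vary by less than $c/4$ on the support of each $V_{\ell,z}$. Choose $z$ so that $V=V_{\ell,z}$ equals one at $x_0$. Since $\|(\Delta+E_j)v\|_2\le\delta$, \eqref{had} gives
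\begin{equation}\label{split}
\la\dot Pv,v\ra-\la\dot Pe_j,e_j\ra\ge\eta:=j^{-C_1},
\end{equation}
provided that $\delta\le j^{-C_2}$.

Let $S=E_1+\dots+E_j$, and for any $z\in I_\ell$ put
\[
\Theta_z=S(p+\tau V_{\ell,z})+S(p-\tau V_{\ell,z})-2S(p),\qquad0<\tau\le j^{-C}.
\]
The sum $S$ is the minimum of the trace of the operator over $j$-dimensional subspaces. Testing with the span of $e_1,\dots,e_j$ and using \eqref{Ptau}, we find $\Lambda=j^C$ such that $S$ is $\Lambda$-Lipschitz in the direction $V_{\ell,z}$ and $\Theta_z\le\Lambda\tau^2$ for every $\omega$. When \eqref{split} holds, we replace $e_j$ by $v$ in the test space for $p-\tau V$. Taking $\delta=\eta\tau/2$, we get
\begin{equation}\label{kink}
\Theta_z\le\delta-\eta\tau+\Lambda\tau^2=\Lambda\tau^2-\eta\tau/2 .
\end{equation}

On the other hand, let $t=a_\ell\omega_{\ell,z}$ and freeze the other variables. Then
\[
\int_{-a_\ell}^{a_\ell}\Theta_z\,dt=\Bigl(\int_{a_\ell}^{a_\ell+\tau}-\int_{-a_\ell}^{-a_\ell+\tau}\Bigr)\bigl(S(t)-S(t-\tau)\bigr)\,dt=O(\Lambda\tau^2).
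\]
So the nonnegative variable $\Lambda\tau^2-\Theta_z$ has expectation $O(\Lambda\tau^2/a_\ell)$, and \eqref{kink} has probability $O(\Lambda\tau/(a_\ell\eta))$. Summing over $z\in I_\ell$,
\[
\mathbb P(E_{j+1}-E_j\le\eta\tau/2)\le j^C\tau .
\]
Take $\tau$ to be a sufficiently negative power of $j$ and apply the Borel--Cantelli lemma.
\end{proof}

\subsection{Derivatives of eigenfunctions}

Suppose now that
\begin{equation}\label{isolated}
|E_i-E_j|\ge j^{-D_0}\quad\text{for all }i\ne j .
\end{equation}
For $h\in H^{3/2}(\partial\D)$ there is a unique $w=\Pp h\in H^2(\D)$ with
\begin{equation}\label{poisson}
(\Delta+E_j)w=c(h)e_j,\quad w|_{\partial\D}=h,\quad w\perp e_j,\qquad\text{where }c(h)=-\int_{\partial\D}h\psi_j .
\end{equation}
Put $\N h=\partial_\nu\Pp h$. This operator is real, and Green's formula shows that it is symmetric:
\begin{equation}\label{symm}
\int_{\partial\D}h_1\,\N h_2=\int_{\partial\D}h_2\,\N h_1 .
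\end{equation}
By \eqref{isolated} and the Schauder estimates,
\begin{equation}\label{Pbound}
\|\Pp h\|_{C^2(\overline\D)}\le j^C\|h\|_{C^3(\partial\D)} .
\end{equation}
Fix a countable basis $\mathcal B$ of open subsets of $\Sigma$.

\begin{lemma}\label{deriv}
The following holds almost surely. For each $\Gamma\in\mathcal B$ and each integer $A$ there is $A'$ such that, for all large $j$, the bound $\|\psi_j\|_{L^2(\Gamma)}\le j^{-A'}$ implies
\[
\|\N(\kappa V\psi_j)\|_{L^2(\Gamma)}\le j^{-A}
\]
for every $V=V_{\ell,z}$ with $2^\ell\le j^A$ and $\supp V\cap\overline\Gamma=\emptyset$.
\end{lemma}

\begin{proof}
Assume \eqref{isolated}. By \eqref{Ptau} and the contour integral for the spectral projection, the $j$th eigenvalue of $P_\tau$ stays simple for $|\tau|\le j^{-C}$. It has a normalized real eigenfunction $e(\tau)$ whose first two $\tau$-derivatives are bounded by $j^C$ in $H^2$. At $\tau=0$ we have $\dot e\in H^2\cap H_0^1$, $\dot e\perp e_j$, and
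\[
(\Delta+E_j)\dot e=\dot Pe_j-\dot E_je_j,\qquad(\Delta+E_j)\A e_j=\dot Pe_j .
\]
Hence $\A e_j-\dot e$ satisfies \eqref{poisson} with $h=\kappa V\psi_j$. Since $Y$ vanishes near $\Gamma$, the function $H(\tau)=\partial_\nu e(\tau)|_\Gamma\in L^2(\Gamma)$ is, up to sign, the restriction of $\psi_j$ for $\D_{p+\tau V}$, and
\[
H'(0)=-\N(\kappa V\psi_j)|_\Gamma,\qquad\|H''(\tau)\|\le j^C .
\]

Freeze all variables except $t=a_\ell\omega_{\ell,z}$. Let $T$ be the set of $t$ at which \eqref{isolated} holds, $\|H(0)\|\le\delta$, and $\|H'(0)\|>j^{-A}$. If $t_0\in T$, Taylor's formula gives
\[
\|H(\tau)\|\ge\tfrac12j^{-A}|\tau|-\delta\quad\text{for }|\tau|\le\tau_0:=j^{-C}.
\]
So $T$ meets each interval of length $\tau_0$ in a set of measure at most $8\delta j^A$, and $\mathbb P(t\in T)\le j^C\delta$. There are at most $j^C$ functions $V$ to consider. Take $\delta=j^{-A'}$ with $A'$ large, and use the Borel--Cantelli lemma and Lemma \ref{gap}.
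\end{proof}

\section{Pointwise estimates}

We now fix a domain for which Lemmas \ref{gap} and \ref{deriv} hold. The rest of the argument is deterministic. We write $\lambda=\lambda_j$ and, for a constant $K\ge1$,
\[
L=K\log\lambda,\qquad r=L/\lambda,\qquad\Gamma_{x,r}=\partial\D\cap B(x,r).
\]

We need the following case of \cite[Theorem 5.1]{LM}. Let $W$ solve $\operatorname{div}(a\nabla W)=0$ in $B_4\subset\R^m$, with $a$ symmetric, uniformly elliptic and Lipschitz. If $F\subset B_2$ has $(m-1)$-dimensional Hausdorff content at least $c>0$, then
\begin{equation}\label{LM}
\sup_{B_2}|\nabla W|\le C\Bigl(\sup_F|\nabla W|\Bigr)^\gamma\Bigl(\sup_{B_4}|\nabla W|\Bigr)^{1-\gamma}.
\end{equation}
Here $C$ and $\gamma\in(0,1)$ depend only on $m$, $c$, and the ellipticity and Lipschitz constants. The passage to the boundary by reflection is as in \cite{BZ}.

\begin{lemma}\label{small}
Let $x\in\partial\D$ and $0<\delta\le1$. Suppose that
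\[
(\Delta+E_j)w=be_j,\qquad|b|\le\delta,\qquad\|w\|_{C^2(\overline\D)}\le j^{C_0},
\]
and that $w=0$ on $\Gamma_{x,5r}$. If $|\partial_\nu w|\le\delta$ on at least half of $\Gamma_{x,r}$ in measure, then $|\partial_\nu w|\le j^C\delta^\gamma$ on all of $\Gamma_{x,r}$. The constants $C$ and $\gamma>0$ do not depend on $x$, $j$ or $\delta$.
\end{lemma}

\begin{proof}
The function
\[
W(y,s)=e^{\lambda s}\Bigl(w(y)-\frac{bs}{2\lambda}e_j(y)\Bigr)
\]
is harmonic in $\D\times\R$ and vanishes on $\Gamma_{x,5r}\times\R$. Its odd reflection in boundary normal coordinates solves a divergence form equation with Lipschitz coefficients. Rescale by $r$, and let $F$ correspond to the product of the given half of $\Gamma_{x,r}$ with $[-r,r]$. On the boundary $|\nabla W|=|\partial_\nu W|$, and $e^{\lambda|s|}\le\lambda^{5K}$ for $|s|\le5r$. So \eqref{LM}, with $m=n+1$ and applied to the real and imaginary parts, gives the claim.
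\end{proof}

A \emph{chord} will be a segment whose interior lies in $\D$ and which meets $\partial\D$ transversally at both ends. The next lemma is the lower bound for $\N$ described in the introduction. The beam in its proof is a regular version of the complex source beam of Deschamps \cite{Des}.

\begin{lemma}\label{flux}
Let $[x_0,y_0]$ be a chord, and let $\Gamma$ be a small neighborhood of $y_0$ in $\partial\D$. There are $K$, $C$ and a neighborhood $\Gamma'$ of $x_0$ with the following property. If $j$ is large and $\|\psi_j\|_{L^2(\Gamma)}\le j^{-C}$, then for each $x\in\Gamma'$ there is $h$, supported in $\Gamma$, with
\[
\|h\|_{C^3}\lesssim\lambda^3,\qquad\sup_{\Gamma_{x,r}}|\N h|\ge\lambda^{-n}.
\]
\end{lemma}

\begin{proof}
Let $\theta_0$ be the unit vector pointing from $x_0$ to $y_0$. With $\xi=y-x$, set
\[
\phi(y)=\int_{\mathbb S^{n-1}}e^{i\lambda\xi\cdot\theta}\,b(\theta)\,d\theta,\qquad b(\theta)=e^{L(\theta\cdot\theta_0-1)} .
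\]
Then $(\Delta+\lambda^2)\phi=0$ and $|\partial^\mu\phi|\lesssim\lambda^{|\mu|}$. If $\alpha$ is the angle between $\xi$ and $\theta_0$, we claim that
\begin{equation}\label{cone}
|\phi(y)|\lesssim e^{-\frac14L\sin^2\alpha}\quad\text{when }|\xi|\ge r .
\end{equation}
By rotation invariance and analytic continuation, $\phi=e^{-L}\int e^{L(s+it)\theta_1}d\theta$, where
\[
(s+it)^2=1-\rho^2+2i\rho\cos\alpha,\qquad\rho=|\xi|/r\ge1 .
\]
The real and imaginary parts of this equation give $1+t^2=s^2+\rho^2$ and $(1-s^2)(1+t^2)=\rho^2\sin^2\alpha$. Hence $|s|\le1$ and $1-s^2\ge\frac12\sin^2\alpha$, which proves \eqref{cone}.

Fix $\chi\in C_c^\infty(\R^n)$ with $0\le\chi\le1$, equal to one near the chord and supported very close to it. The boundary values of $\Phi=\chi\phi$ are then $h+h_1$, with $h$ supported in $\Gamma$ and $h_1$ supported near $x_0$. By transversality, the line through $x_0$ and $y_0$ leaves $\overline\D$ just beyond each end of the chord. So this line does not meet the compact set $\supp\nabla\chi\cap\overline\D$. For $x$ near $x_0$, it follows that $\sin\alpha$ is bounded below near that set. By transversality it is also bounded below on $\supp h_1\setminus\{x\}$. Thus \eqref{cone} and interior estimates give
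\begin{equation}\label{beamerror}
\|(\Delta+E_j)\Phi\|_{L^2(\D)}+\sup_{\partial\D\setminus\Gamma_{x,r}}|h_1|\lesssim\lambda^{1-cK},
\end{equation}
with $c>0$ independent of $K$.

On $\supp h$ we have $|\xi|\approx1$, and $\hat\xi=\xi/|\xi|$ satisfies $\hat\xi\cdot\nu\gtrsim1$ and $\hat\xi\cdot\theta_0\ge0$. Derivatives of $b$ are bounded by powers of $L$, and $b(-\hat\xi)\le\lambda^{-1}$. Stationary phase therefore gives, with $c_n\neq0$,
\[
(\phi,\ \nabla\phi/i\lambda)=c_n(\lambda|\xi|)^{-\frac{n-1}2}e^{i\lambda|\xi|}\bigl(b(\hat\xi)\,(1,\hat\xi)+O(\lambda^{-1/2})\bigr).
\]
The ray from $x$ in the direction $\theta_0$ meets $\Gamma$ where $\chi=1$. Hence the flux through $\Gamma$ satisfies
\begin{equation}\label{fluxbound}
\Im\int_\Gamma\overline\Phi\,\partial_\nu\Phi\gtrsim\lambda^{2-n}L^{-\frac{n-1}2}.
\end{equation}

Now apply Green's formula to $\overline\Phi$ and $w=\Pp h$:
\[
\int_{\partial\D}\overline{h_1}\,\N h+\int_{\partial\D}\overline h\,\N h-\int_\Gamma\Phi\,\partial_\nu\overline\Phi
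=\int_\D\Bigl(c(h)e_j\overline\Phi-w\,(\Delta+E_j)\overline\Phi\Bigr).
\]
The second term is real, because $\N$ is real and symmetric. We take imaginary parts and use \eqref{Pbound}, \eqref{beamerror} and \eqref{fluxbound}. For large $j$,
\[
\Bigl|\int_{\Gamma_{x,r}}\overline{h_1}\,\N h\Bigr|\ge\lambda^{1-n}-j^{C'}\bigl(\lambda^{-cK}+\|\psi_j\|_{L^2(\Gamma)}\bigr),
\]
where $C'$ does not depend on $K$. Since $|h_1|\lesssim1$, the lemma follows on taking $K$ and $C$ large.
\end{proof}

\begin{prop}\label{step}
Let $[x_0,y_0]$ be a chord. If $\psi_j=O(j^{-\infty})$ in $L^2$ near $y_0$ along some sequence of indices $j$, then the same is true near $x_0$.
\end{prop}

\begin{proof}
Choose a small $\Gamma\in\mathcal B$ containing $y_0$ on which the hypothesis holds, with $x_0\notin\overline\Gamma$. Take $K$, $\Gamma'$, $x$ and $h$ from Lemma \ref{flux}, shrinking $\Gamma'$ so that it stays away from $\overline\Gamma$. All bounds below are uniform in $x\in\Gamma'$.

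Fix $A$. Let $V=V_{\ell,z}$, with $2^\ell\approx j^{A/n}$, be a bump whose support meets $\Gamma_{x,r}$. By \eqref{symm} and Lemma \ref{deriv},
\[
\Bigl|\int_{\partial\D}\kappa V\,\psi_j\,\N h\Bigr|=\Bigl|\int_\Gamma h\,\N(\kappa V\psi_j)\Bigr|\lesssim j^{-A}.
\]
Here $\int\kappa V\approx j^{-A(n-1)/n}$. The function $\psi_j\N h$ has Lipschitz norm at most $j^C$, with $C$ independent of $A$. Hence $|\psi_j\N h|\lesssim j^{C-A/n}$ on $\Gamma_{x,r}$. As $A$ is arbitrary,
\[
\psi_j\,\N h=O(j^{-\infty})\quad\text{on }\Gamma_{x,r}.
\]

Given $A$, one of the two factors is therefore at most $j^{-A}$ on half of $\Gamma_{x,r}$. Suppose that it is $\N h$. Since $c(h)=O(j^{-\infty})$, Lemma \ref{small} applies to $\Pp h$ and gives $|\N h|\le j^{C-\gamma A}$ on $\Gamma_{x,r}$. For large $A$ this contradicts Lemma \ref{flux}. So it is $\psi_j$, and Lemma \ref{small} applied to $e_j$ gives $|\psi_j(x)|\le j^{C-\gamma A}$.
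\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The first bound is Lemma \ref{gap}. If the second fails, then $\|\psi_j\|_{L^2(\Gamma)}=O(j^{-\infty})$ along some sequence. Let $\mathcal Z$ be the set of points of $\partial\D$ near which $\psi_j=O(j^{-\infty})$ in $L^2$ along this sequence. It is open and nonempty.

It is also closed. Indeed, let $x\in\overline{\mathcal Z}$. By Sard's theorem applied to $y\mapsto(y-x)/|y-x|$ on $\partial\D\setminus\{x\}$, there is a chord $[x,y]$. All boundary points near $x$ are then joined to $y$ by chords, and some of them lie in $\mathcal Z$. Two applications of Proposition \ref{step} give $y\in\mathcal Z$ and then $x\in\mathcal Z$.

If $\mathcal Z\ne\partial\D$, consider a shortest path in $\overline\D$ between the disjoint compact sets $\mathcal Z$ and $\partial\D\setminus\mathcal Z$. It touches $\partial\D$ only at its ends, so it is a segment normal to $\partial\D$ at both ends. This contradicts Proposition \ref{step}. Hence $\mathcal Z=\partial\D$, and by compactness $\|\psi_j\|_{L^2(\partial\D)}=O(j^{-\infty})$ along the sequence. This contradicts \eqref{basic}.
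\end{proof}

\section{$L^2$ estimates}

We return to the exterior domain. Norms over sets such as $\{|x|<R\}$ are taken over their intersection with $\ext$, unless the equation is posed on all of $\R^n$.

\subsection{The resolvent and local energy}

\begin{proof}[Proof of \eqref{res}]
Let $R\ge3$ be an integer with $\supp\chi\subset\{|x|<R-1\}$. Add the sphere $\{|x|=R+5\}$ to $\Sigma$, and perturb it independently as in \eqref{random}. By Fubini's theorem, for almost every $\K$ and every such $R$ there is a hypersurface $\Gamma\subset\{|x|>R+4\}$ such that Theorem \ref{thm3} holds for the domain $\D$ between $\partial\K$ and $\Gamma$.

We claim that, for large $\lambda$,
\begin{equation}\label{noquasi}
\|v\|_2\le\lambda^C\|(\Delta+\lambda^2)v\|_2\quad\text{if }v\in H^2\cap H_0^1(\D)\text{ vanishes near }\Gamma .
\end{equation}
Let $E_j$ be an eigenvalue nearest to $\lambda^2$, and write $v=be_j+v^\perp$ with $v^\perp\perp e_j$. The gap estimate gives $\|v^\perp\|_{H^2}\le\lambda^C\|(\Delta+\lambda^2)v\|_2$. On $\Gamma$ we have $b\,\partial_\nu e_j=-\partial_\nu v^\perp$, so the lower bound for $\partial_\nu e_j$ controls $b$. This proves \eqref{noquasi}.

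Let $w=R(\lambda)\chi F$ and $m=\|w\|_{L^2(|x|<R+4)}$. Since $w$ is an outgoing solution of the homogeneous equation in $\{|x|>R-1\}$, \cite[Proposition 2.2]{Burq} gives
\begin{multline*}
\int_{|x|=R+1}\bigl(|w|^2+\lambda^{-2}|\nabla w|^2\bigr)\lesssim\lambda^{-1}\Bigl|\Im\int_{|x|=R+1}\overline w\,\partial_rw\Bigr|\\
+e^{-c\lambda}\int_{|x|=R}\bigl(|w|^2+\lambda^{-2}|\nabla w|^2\bigr).
\end{multline*}
By Green's formula the flux on the right is $O(\|F\|_2m)$, and by interior regularity the last integral is at most $\lambda^Cm^2$. Representing $w$ by its Cauchy data on $\{|x|=R+1\}$, we obtain
\[
\|w\|_{H^1(R+2<|x|<R+4)}\le\lambda^C\bigl((\|F\|_2m)^{1/2}+e^{-c\lambda/2}m\bigr).
\]
Apply \eqref{noquasi} to $w$ times a cutoff that equals one on $\{|x|\le R+2\}$ and is supported in $\{|x|<R+3\}$. We get
\[
m\le\lambda^C\bigl(\|F\|_2+(\|F\|_2m)^{1/2}+e^{-c\lambda/2}m\bigr),
\]
and hence $m\le\lambda^{C'}\|F\|_2$ for large $\lambda$. Negative $\lambda$ are handled by conjugation. Finally, for $n\ge3$ and a connected exterior, the cutoff Dirichlet resolvent is continuous on $\{\Im\lambda\ge0\}$; see \cite{Burq,DyZ}. This covers bounded $\lambda$.
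\end{proof}

From now on, $\K$ is any obstacle that satisfies \eqref{res} for all $\chi$.

\begin{prop}\label{conv}
Let $R>1$, and let $\sigma$ be as in Theorem \ref{thm2}. There is $D$ with the following property. If $\Box w=G$, $w|_{\partial\K}=0$, $w=0$ for $t\le0$, and $G=0$ for $|x|>R$, then
\[
\|w(t,\cdot)\|_{L^2(|x|<R)}\lesssim\sum_{j\le D}\int_0^t\la t-s\ra^{-\sigma}\|\partial_s^jG(s,\cdot)\|_2\,ds .
\]
\end{prop}

\begin{proof}
Take cutoffs with $\chi_1=1$ near $\K$ and $\chi=1$ near $\supp\chi_1\cup\{|x|\le R\}$. Put $\bR=\chi R(\lambda)\chi$ and $\bR_0=\chi R_0(\lambda)\chi$, where $R_0(\lambda)$ is the free resolvent. For $\Im\lambda>0$ we have $\partial_\lambda R(\lambda)=2\lambda R(\lambda)^2$, the identity
\[
R(\lambda)(1-\chi_1)=(1-\chi_1-R(\lambda)[\Delta,\chi_1])R_0(\lambda),
\]
and its transpose. These give a form of Vodev's identity \cite{Vod}:
\[
\partial_\lambda\bR=2\lambda\,\bR\chi_1(2-\chi_1)\bR+(1-\chi_1-\bR[\Delta,\chi_1])\,\partial_\lambda\bR_0\,(1-\chi_1+[\Delta,\chi_1]\bR).
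\]
It extends to real $\lambda\ne0$. The commutator terms are controlled by interior regularity.

All derivatives of $\bR_0$ are bounded for real $|\lambda|\ge1$. The family $\bR_0$ is entire if $n$ is odd. If $n$ is even, it has the form $F_1(\lambda)+\lambda^{n-2}\log\lambda\,F_2(\lambda)$ with $F_1,F_2$ entire. Differentiating the identity repeatedly and using \eqref{res}, we see that each derivative of $\bR$ is polynomially bounded for $|\lambda|\ge1$. We also see that $\bR$ is smooth at $0$ if $n$ is odd. If $n$ is even, then $\bR\in C^{n-3}(\R)$ and, for any $\delta>0$,
\[
\|\partial_\lambda^m\bR\|\lesssim|\lambda|^{n-2-m-\delta},\qquad m\ge n-2,\quad0<|\lambda|\le1 .
\]
By integration by parts, the inverse Fourier transform $\mathcal M(t)$ of $(\lambda+i)^{-D}\bR(\lambda)$ is $O(\la t\ra^{-\sigma})$ when $D$ is large. It vanishes for $t<0$, and $\chi w=\mathcal M*(i\partial_t+i)^DG$.
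\end{proof}

To deduce \eqref{led}, let $\eta(t)$ vanish for $t\le1/2$ and equal one for $t\ge1$. Apply Proposition \ref{conv}, with $R+1$ in place of $R$, to $\partial_t^i(\eta u)$ for $i\le2$. The forcing terms are supported in $t\le1$, and they are bounded by conservation of energy and Hardy's inequality. The spatial gradient is recovered from the elliptic estimate for $\Delta u=\partial_t^2u$. This completes the proof of Theorem \ref{thm2}.

\subsection{Estimates in $L^1$ of time}

Let $n\ge4$. On a time interval $[0,T]$, define
\begin{gather*}
\|w\|_X=\sup_{R\ge4}R^{-1}\int_0^T\|w\|_{L^2(|x|<R)}\,dt,\\
\|F\|_Y=\int_0^T\Bigl(\|F\|_{L^2(|x|<4)}+\bigl\||x|^{-\frac{n-2}2}F\bigr\|_{L^1_rL^2_\theta(|x|\ge4)}\Bigr)dt .
\end{gather*}
The mixed norm is taken in polar coordinates, with radial measure $r^{n-1}dr$. Constants do not depend on $T$.

\begin{lemma}\label{free}
Let $\Box w=F$ on $\R\times\R^n$, with $w=0$ for $t\le0$ and $F=0$ for $|x|<1$. Then
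\[
\|w\|_{L^\infty L^2}+\|w\|_X\lesssim\|F\|_Y .
\]
\end{lemma}

\begin{proof}
By Duhamel's principle and additivity of the $L^1_r$ norm, it suffices to treat the free wave with data $(0,F)$, where $F$ is supported in $\rho\le|x|\le\rho+1$ and $\rho\ge1$. Let $m=\||x|^{-(n-2)/2}F\|_{L^1_rL^2_\theta}$. The inequality $\|F\|_{\dot H^{-1}}\lesssim m$ of \cite{DZ,DMSZ} gives $\|w(t,\cdot)\|_2\lesssim m$.

On $\{|x|<R\}$, $w$ vanishes for $t<\rho-R$. The interval $[\rho-R,\rho+1+2R]$ contributes $O(Rm)$ to $\int\|w\|_{L^2(|x|<R)}dt$. At later times the fundamental solution is $O((t^2-|x-y|^2)^{-(n-1)/2})$ on the relevant set, and $\|F\|_1\lesssim\rho^{(n-2)/2}m$. The remaining contribution is therefore bounded by a constant times
\[
R^{\frac n2}\rho^{\frac{n-2}2}m\int_{2R}^\infty\bigl(s(s+\rho)\bigr)^{-\frac{n-1}2}ds\lesssim\frac{R^{3/2}\rho^{\frac{n-2}2}}{(R+\rho)^{\frac{n-1}2}}\,m\le Rm .\qedhere
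\]
\end{proof}

Fix a smooth function $\beta$ with $\beta=0$ for $|x|\le1$ and $\beta=1$ for $|x|\ge2$.

\begin{prop}\label{exterior}
There is $D$ such that, if $\Box w=F$ on $\R\times\ext$, $w|_{\partial\K}=0$ and $w=0$ for $t\le0$, then
\[
\|w\|_{L^\infty L^2}+\|w\|_X\lesssim\sum_{j\le D}\|\partial_t^jF\|_Y .
\]
\end{prop}

\begin{proof}
Let $w_0$ be the free solution with forcing term $\mathbf 1_{|x|\ge4}F$. Then $w_1=w-\beta w_0$ solves the Dirichlet problem with forcing term
\[
G=\mathbf 1_{|x|<4}F+[\Delta,\beta]w_0 .
\]
Since $\Delta w_0=\partial_t^2w_0$ for $|x|<4$, Lemma \ref{free} gives $\|\partial_t^jG\|_{L^1L^2}\lesssim\sum_{i\le j+2}\|\partial_t^iF\|_Y$. Proposition \ref{conv} with $\sigma=2$ now bounds $w_1$ and $\partial_t^2w_1$ on $\{|x|<4\}$, both in $L^1L^2$ and in $L^\infty L^2$. By the elliptic estimate, $\nabla w_1$ is then bounded in $L^1L^2(|x|<2)$. Finally,
\[
\Box(\beta w_1)=\beta G-[\Delta,\beta]w_1
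\]
is supported in $1\le|x|\le4$, so Lemma \ref{free} applies to $\beta w_1$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $\K$ satisfy \eqref{res}, and let $D$ be as in Proposition \ref{exterior}. Put $S=\lfloor n/2\rfloor+2$, so that $\partial\K$ is of class $C^{S+2}$. Let $Z$ denote the spatial vector fields $\partial_i$ and $x_i\partial_l-x_l\partial_i$. Let $U$ denote the collection of space-time derivatives of $u$ of order at most two. Set
\[
N_1=N_0-D-S-10,\qquad N_2=N_1-S-3,
\]
with $N_0$ so large that $N_2\ge N_0/2$. We shall bound
\begin{multline*}
M(T)=\sup_{t\le T}\sum_{\substack{j+|\alpha|\le N_0\\|\alpha|\le S+2}}\|\partial_t^j\partial_x^\alpha u\|_2
+\sup_{t\le T}\sum_{\substack{j+|\alpha|\le N_1\\|\alpha|\le S}}\|\partial_t^jZ^\alpha U\|_2\\
+\sum_{\substack{j\le N_2\\|\alpha|\le S}}\|\partial_t^jZ^\alpha U\|_X .
\end{multline*}
Call the three terms $I$, $II$ and $III$. None of them contains more than $S+2$ spatial derivatives.

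The data vanish near $\partial\K$, so the compatibility conditions hold. The usual iteration \cite{DH,KSS} uses only the energy inequality for time derivatives and elliptic regularity up to order $S+2$. It gives a unique solution on $[0,2]$ with $\partial_t^ju\in C_tH^{S+2}$ for all $j$, and this solution continues as long as $I$ remains small. It vanishes for $|x|>t+R_0$.

Take $N=N_0+S+2$, and replace $u$ by $\eta(t)u$ with $\eta$ as in Section 4. Then $u=0$ for $t\le0$, and the equation acquires a forcing term $F_0$. This term is supported in $\{t\le1,\ |x|\le R_0+1\}$ and satisfies $\sum_{j\le N_0}\|\partial_t^jF_0\|_{H^S}\lesssim\eps$. It contributes $O(\eps)$ to each estimate below.

Let $\Lambda_T=\log(2+T)$ if $n=4$, and $\Lambda_T=1$ if $n\ge5$. Assuming that $M=M(T)$ is small, we shall prove
\begin{equation}\label{goal}
M\lesssim\mathcal E:=\eps+M^2\Lambda_T .
\end{equation}

\smallskip\noindent\textbf{Products.}
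Let $A_4=\{|x|<4\}\setminus\K$, and let $A_R=\{R/2\le|x|<R\}$ for dyadic $R\ge8$. Write $\|v\|_{a,R}=\sum_{|\alpha|\le a}\|Z^\alpha v\|_{L^2(A_R)}$. Sobolev embedding on $A_4$, and in polar coordinates on $A_R$, shows that for $a+b\ge S-1$,
\begin{align}
\|vw\|_{L^2(A_R)}&\lesssim R^{-\frac{n-1}2}\|v\|_{a,R}\|w\|_{b,R},\label{prod1}\\
\|vw\|_{L^1_rL^2_\theta(A_R)}&\lesssim\|v\|_{a,R}\|w\|_{b,R}\qquad(R\ge8).\label{prod2}
\end{align}
It also gives $\|v\|_{L^\infty(A_R)}\lesssim R^{-(n-1)/2}\|v\|_{S,R}$. Only $R\lesssim T+R_0$ occur. Hence, for $j\le N_2$,
\begin{equation}\label{low}
\begin{split}
\sum_RR^{-\frac{n-1}2}\int_0^T\|\partial_t^jU\|_{S,R}\,dt&\lesssim III,\\
\sum_RR^{-\frac{n-2}2}\int_0^T\|\partial_t^jU\|_{S,R}\,dt&\lesssim\Lambda_T\,III .
\end{split}
\end{equation}
In each product below, the factor with fewer time derivatives has at most $N_2$ of them. In norms that are $L^1$ in time, we estimate that factor by \eqref{low} and the other by $I$ or $II$.

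Write $\Box_B=\Box-B^{\alpha\beta}(u,u')\partial_\alpha\partial_\beta$. Since $\|B\|_{L^\infty L^\infty}+\|B'\|_{L^1L^\infty}\lesssim M$, the energy inequality gives
\begin{equation}\label{energy}
\|w'\|_{L^\infty L^2}\lesssim\|\Box_Bw\|_{L^1L^2}
\end{equation}
whenever $w$ vanishes on $\partial\K$ and for $t\le0$.

\smallskip\noindent\textbf{Bounds near the obstacle.}
For $j\le N_0-2$, \eqref{prod1}--\eqref{low} give $\|\partial_t^jQ\|_Y\lesssim I\cdot III\,\Lambda_T$. By Proposition \ref{exterior},
\begin{equation}\label{norot}
\|\partial_t^ju\|_{L^\infty L^2}+\|\partial_t^ju\|_X\lesssim\mathcal E,\qquad j\le N_0-D-2 .
\end{equation}
If $s\le S$ and $i+s\le N_0-2$, then \eqref{prod1} also gives
\[
\|\partial_t^iQ\|_{L^1H^s(|x|<8)}\lesssim I\cdot III .
\]
We apply elliptic regularity to $\Delta\partial_t^iu=\partial_t^{i+2}u-\partial_t^iQ$ repeatedly, on balls shrinking from radius $8$ to radius $4$. With \eqref{norot}, this yields
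\begin{equation}\label{near}
\|\partial_t^ju\|_{L^1H^{S+2}(|x|<4)}\lesssim\mathcal E,\qquad j\le N_0-D-S-5 .
\end{equation}

\smallskip\noindent\textbf{Bound for $I$.}
For $j\le N_0-1$, the function $\partial_t^ju$ satisfies the boundary condition. Each term of $\Box_B\partial_t^ju$ is a product of a factor bounded in $L^\infty L^2$ by $I$ and a factor bounded in $L^1L^\infty$ by $III$. So \eqref{energy} gives $\|\partial_t^ju'\|_{L^\infty L^2}\lesssim\mathcal E$. The norm of $u$ itself is bounded in \eqref{norot}. For $2\le s\le S+2$ and $j+s\le N_0$, elliptic regularity gives
\[
\|\partial_t^ju\|_{H^s}\lesssim\|\partial_t^{j+2}u\|_{H^{s-2}}+\|\partial_t^ju\|_{H^1}+\|\partial_t^jQ\|_{H^{s-2}}+\eps .
\]
The term involving $Q$ is $O(I^2)$, because $H^S\cdot H^{s-2}\subset H^{s-2}$. Induction on $s$ gives $I\lesssim\mathcal E$.

\smallskip\noindent\textbf{Bound for $II$.}
On $\{|x|<4\}$ this term is controlled by $I$. It remains to consider $v=\beta u$, which we regard as a function on $\R\times\R^n$.

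For $j\le N_1-S$ and $|\alpha|\le S$, we use \eqref{prod1}--\eqref{low} for $\beta Q$ and \eqref{near} for $[\Delta,\beta]u$. This gives
\begin{equation}\label{boxv}
\|\partial_t^jZ^\alpha\Box v\|_Y+\|\partial_t^jZ^\alpha\Box v\|_{L^1L^2}\lesssim\mathcal E .
\end{equation}
By Lemma \ref{free}, in the same range,
\begin{equation}\label{rot}
\|\partial_t^jZ^\alpha v\|_{L^\infty L^2}+\|\partial_t^jZ^\alpha v\|_X\lesssim\mathcal E .
\end{equation}

Next let $j+|\alpha|\le N_1+1$ and $|\alpha|\le S$. The linear part of $\Box_B\partial_t^jZ^\alpha v$ is $-\partial_t^jZ^\alpha[\Delta,\beta]u$, which is $O(\mathcal E)$ in $L^1L^2$ by \eqref{near}. The quadratic part is a sum of bounded multiples of products
\[
\partial_t^{j_1}Z^{\alpha_1}U\cdot\partial_t^{j_2}Z^{\alpha_2}U,\qquad j_2\le j_1,\quad|\alpha_1|+|\alpha_2|\le S,
\]
where $j_i+|\alpha_i|\le N_1$ for $i=1,2$ and $j_1+j_2+|\alpha_1|+|\alpha_2|\le N_1+1$. (If all $N_1+1$ vector fields fall on $u$ or $u'$, one time derivative is absorbed into $U$.) The second factor admits $S-|\alpha_2|$ further fields $Z$ within $III$. The first admits at least $\max(|\alpha_2|-1,0)$ further fields within $II$. So \eqref{prod1} and \eqref{low} bound the product in $L^1L^2$ by $II\cdot III$. By \eqref{energy},
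\[
\|(\partial_t^jZ^\alpha v)'\|_{L^\infty L^2}\lesssim\mathcal E .
\]

Together with \eqref{rot}, this controls all terms of $II$ except those with two spatial derivatives in $U$. For these, with $j+|\alpha|\le N_1$, we use
\[
\|\nabla_x^2\partial_t^jZ^\alpha v\|_2\le\|\partial_t^{j+2}Z^\alpha v\|_2+\|\partial_t^jZ^\alpha\Box v\|_2 .
\]
The last term is $O(II^2+I+\eps)$ by \eqref{prod1}. Hence $II\lesssim\mathcal E$.

\smallskip\noindent\textbf{Bound for $III$.}
On $\{|x|<4\}$ this term is controlled by \eqref{near}. The interior elliptic estimate on balls of radii $R$ and $2R$ gives
\[
\sum_{|\mu|\le2}\|\partial_x^\mu w\|_X\lesssim\|w\|_X+\|\partial_t^2w\|_X+\|\Box w\|_{L^1L^2}
\]
for functions on $\R\times\R^n$. Apply this to $w=\partial_t^jZ^\alpha v$ with $j\le N_2+1$ and $|\alpha|\le S$. Since $N_2+3=N_1-S$, \eqref{boxv} and \eqref{rot} show that $III\lesssim\mathcal E$.

\smallskip\noindent\textbf{Conclusion.}
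We have proved \eqref{goal}; that is, $M\le C\eps+CM^2\Lambda_T$ as long as $M$ is small. The function $M(T)$ is continuous and $M(0)=0$. Therefore $M(T)\le2C\eps$ whenever $\eps$ is small and $4C^2\eps\Lambda_T<1$. For $n\ge5$ this allows every $T$, and for $n=4$ it allows $T\le\exp(c/\eps)$. The local theory continues the solution throughout this range, which proves Theorem \ref{thm1}.\qed

\end{document}
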